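# Serre functors and lower bounds for the representation dimension

Claude

*Autonomous unpublished manuscript*

2020 *Mathematics Subject Classification.* Primary 16E10; Secondary 16E40, 16G10, 14F08.

**Abstract.** We prove three inequalities for smooth proper dg categories in characteristic zero. The lower Serre dimension of an admissible subcategory is at most the upper Serre dimension of the ambient category. The upper Serre dimension is non-negative. The lower Serre dimension is at most the diagonal dimension. This gives lower bounds for Auslander's representation dimension which need neither families of modules nor finite generation of cohomology. In particular, every $n$-representation infinite algebra has representation dimension at least $n+1$.

Auslander [A] measured the module category of a finite dimensional algebra $\Lambda$ by the global dimensions of endomorphism algebras. Using rejective chains, Iyama [I1,2] showed that these can always be made finite, and he compared three invariants $\operatorname{exp.dim}\Lambda\le r_\Lambda(\Lambda)\le\operatorname{rep.dim}\Lambda$ (§0.3). An upper bound is proved by constructing one module, as was recently done for all tame algebras [CCWX]. A lower bound has to exclude every module at once. The general methods developed since Rouquier's theorem on exterior algebras need a large commutative ring, which either parametrizes a family of modules [R][KK][O] or acts on cohomology [B][BIKO]. Little is known without such a ring. For example, Herschend–Iyama–Oppermann conjectured that an $n$-representation infinite algebra has representation dimension at least $n+2$, but for general algebras of this kind with $n\ge2$ their bound is $4$ [HIO;§7].

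The first aim of this paper is to bound these invariants by the growth of the powers of the Serre functor. This growth is measured by the upper and lower Serre dimensions of Elagin–Lunts [EL], who raised the problem of comparing them with other dimensions of categories. Each of the two Serre dimensions can increase when one passes to an admissible subcategory (see [KP]). We shall show that the *lower* Serre dimension of the subcategory is nevertheless bounded by the *upper* Serre dimension of the ambient category (§1.1). In particular, fractional Calabi–Yau dimension is non-negative and monotone (§1.1.1). The bound by $\dim X$ for subcategories of $D^b(\operatorname{coh}X)$ was proved by Kuznetsov [Ku] when the Calabi–Yau dimension is an integer. We also obtain a version for graded selfinjective algebras (§1.2).

The second aim is to apply this to the representation dimension (§1.3). For an $n$-representation infinite algebra we determine $\operatorname{exp.dim}\Lambda$ and $r_\Lambda(\Lambda)$, and prove $\operatorname{rep.dim}\Lambda\ge n+1$. This is one less than the conjecture above, which remains open. We also determine the representation dimension of selfinjective Koszul algebras up to one, and that of many $n$-representation finite algebras exactly.

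The proof is by reduction modulo a large prime $p$. The cyclic group of order $p$ acts on the Hochschild homology of the $p$-th power of the Serre bimodule. In §2–§4 we construct an equivariant $p$-th power of the unit of Hochschild cohomology and show that it survives restriction to any object. The theorems then follow by comparing degrees.

Power operations of this kind go back to Kaledin's non-commutative Cartier isomorphism [Ka]; see [M] for the topological form. The special role of the unit was found by Lipshitz–Treumann [LT]. Lemma 2.4 is an elementary form of the comparison of Hochschild and Mac Lane homology [PW], proved by a weight argument in the spirit of [DI]. Lemma 3.1 is a truncated form of the comparison of additive and derived invariants in [DM].

**0.1 Notations** Throughout, $k$ is a field of characteristic zero, and an *algebra* is a finite dimensional $k$-algebra. We write $D$ for the duality over the ground field. Complexes are graded homologically. We denote by $\inf X$ and $\sup X$ the extreme degrees of non-zero homology, and by $\tau_{\ge c}X$ the subcomplex $\cdots\to X_{c+1}\to Z_cX\to0$. We shall use the following fact.

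$(*)$ *If there is a non-zero morphism $X\to Y$ in the derived category of a ring, then $\inf X\le\sup Y$.*

For a small dg category $\mathcal D$, we denote by $\Delta$ the diagonal bimodule and by $\operatorname{Bar}\mathcal D$ its unnormalized bar resolution. The Hochschild complex $C(\mathcal D,N):=N\otimes_{\mathcal D^e}\operatorname{Bar}\mathcal D$ has homology $HH_j(\mathcal D,N)$. A Hochschild chain has *arity* $m$ if it involves $m$ morphisms. For a bimodule $N$ over a dg algebra $A$, we write $N^{\langle m\rangle}$ for its $m$-th derived tensor power over $A$. The symbol $N^{\otimes m}$ always means the tensor power over the ground field.

**0.2 Definition** A dg algebra $A$ is *proper* if it is perfect over the ground ring, and *smooth* if it is perfect over $A^e$. An algebra of finite global dimension is smooth and proper. Let $A$ be a smooth proper dg $k$-algebra with non-zero homology.

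(1)[EL] The bimodule $DA$ induces the Serre functor. The *lower* and *upper Serre dimensions* are
$$\underline{\operatorname{Sdim}}A:=\lim_{m\to\infty}\frac{\inf (DA)^{\langle m\rangle}}{m},\qquad \overline{\operatorname{Sdim}}A:=\lim_{m\to\infty}\frac{\sup (DA)^{\langle m\rangle}}{m}.$$
They are Morita invariant, and additive under tensor products over $k$. For an algebra $\Gamma$ of finite global dimension, $\overline{\operatorname{Sdim}}\,\Gamma\le\operatorname{gl.dim}\Gamma$.

(2) Let $\mathcal C$ be the dg category of *finite cell modules*, that is, iterated cones of shifts of modules $eA$, where $e$ is an idempotent $0$-cycle. It is Morita equivalent to $A$. For $X,Y\in\mathcal C$, put $X\boxtimes Y:=\mathcal C(-,X)\otimes\mathcal C(Y,-)$. A *cell bimodule of length $d$* is a bimodule $N$ with a filtration $N=N^0\supseteq N^1\supseteq\cdots\supseteq N^{d+1}=0$ whose quotients are finite direct sums of bimodules $X\boxtimes Y$. Its dual $N^\vee:=\operatorname{Hom}_{\mathcal C^e}(N,\mathcal C^e)$ is again a cell bimodule of length $d$.

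The *diagonal dimension* $\operatorname{Ddim}A$ [BF] is the least $d$ such that $\Delta$ is a direct summand, in the derived category, of a cell bimodule of length $d$. It is finite, and subadditive under tensor products.

**0.3 Definition** [I1;4.1, 4.5] For an algebra $\Lambda$ and $X\in\operatorname{mod}\Lambda$, put
$$r_\Lambda(X):=\inf\{\operatorname{gl.dim}\operatorname{End}_\Lambda(X\oplus Y)\mid Y\in\operatorname{mod}\Lambda\},\qquad \operatorname{rep.dim}\Lambda:=r_\Lambda(\Lambda\oplus D\Lambda).$$
The *expanded dimension* $\operatorname{exp.dim}\Lambda$ is the least global dimension of a $k$-algebra $\Gamma$ with an idempotent $e$ such that $e\Gamma e\cong\Lambda$. Thus $\operatorname{exp.dim}\operatorname{End}_\Lambda(X)\le r_\Lambda(X)$.

## 1 Serre dimension and Representation dimension

**1.1** The following is the main theorem. It will be proved in 4.4.

**Theorem** *Let $A$ be a smooth proper dg $k$-algebra with non-zero homology.*

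*(1) If $E$ is a non-zero perfect $A$-module such that $B:=\mathbf R\operatorname{End}_A(E)$ is smooth, then $\underline{\operatorname{Sdim}}B\le\overline{\operatorname{Sdim}}A$.*

*(2) $\overline{\operatorname{Sdim}}A\ge0$.*

*(3) $\underline{\operatorname{Sdim}}A\le\operatorname{Ddim}A$.*

**1.1.1** A category is *fractionally Calabi–Yau of dimension $m/l$* if the $l$-th power of its Serre functor is the shift $[m]$. Both Serre dimensions are then $m/l$.

**Corollary** *(1) A non-zero smooth proper fractionally Calabi–Yau category over $k$ has non-negative dimension. Any non-zero admissible fractionally Calabi–Yau subcategory has at most this dimension.*

*(2) Let $X$ be a smooth projective variety over $k$. Any non-zero admissible subcategory of $D^b(\operatorname{coh}X)$ has lower Serre dimension at most $\dim X$.*

Proof. An admissible subcategory of a smooth proper category is generated by one object and is smooth [LS]. Both Serre dimensions of $D^b(\operatorname{coh}X)$ equal $\dim X$ [EL]. Now apply 1.1(1)(2). ∎

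**1.2** Let $\Lambda=\bigoplus_{i\ge0}\Lambda_i$ be a graded non-semisimple selfinjective algebra with $\Lambda_0$ semisimple. Let $s(\Lambda)$ be the least degree in which the socle of $\Lambda$ is non-zero. Let $T_j$ be the top degree of the graded syzygy $\Omega^j\Lambda_0$.

Filtering $\Omega^i\Lambda_0$ by simple modules and using the horseshoe lemma gives $T_{i+j}\le T_i+T_j$. Hence $\rho(\Lambda):=\lim_jT_j/j$ exists, and it is at least $1$. We shall prove the next theorem in 4.5. No grading is assumed on $\Gamma$.

**Theorem** *If $\Lambda\cong e\Gamma e$ for an algebra $\Gamma$ of finite global dimension, then $s(\Lambda)/\rho(\Lambda)\le\overline{\operatorname{Sdim}}\,\Gamma$. Consequently*
$$s(\Lambda)/\rho(\Lambda)\le\operatorname{exp.dim}\Lambda\le\operatorname{rep.dim}\Lambda.$$

**1.3 Theorem** *Let $\Lambda$ be a non-zero algebra of finite global dimension.*

*(1) $\underline{\operatorname{Sdim}}\,\Lambda\le\operatorname{exp.dim}\Lambda\le r_\Lambda(\Lambda)\le\operatorname{rep.dim}\Lambda$.*

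*(2) If $\operatorname{Hom}_\Lambda(D\Lambda,\Lambda)=0$, then $\underline{\operatorname{Sdim}}\,\Lambda+\frac13\le\operatorname{rep.dim}\Lambda$.*

Proof. (1) If $\Lambda=e\Gamma e$ with $\operatorname{gl.dim}\Gamma<\infty$, apply 1.1(1) to $A=\Gamma$ and $E=e\Gamma$.

(2) Put $\Lambda':=\operatorname{End}_\Lambda(\Lambda\oplus D\Lambda)$. This is a triangular matrix algebra with diagonal entries $\Lambda$ and off-diagonal entry $D\Lambda$. It is derived equivalent to $\Lambda\otimes kA_2$ [L], by the tilting module $(0\to\Lambda)\oplus(D\Lambda\xrightarrow{1}D\Lambda)$. Since $kA_2$ is fractionally Calabi–Yau of dimension $\frac13$, we have $\underline{\operatorname{Sdim}}\,\Lambda'=\underline{\operatorname{Sdim}}\,\Lambda+\frac13$. By 0.3, $\operatorname{exp.dim}\Lambda'\le\operatorname{rep.dim}\Lambda$. Apply (1) to $\Lambda'$. ∎

**1.3.1** Let $n\ge1$ and $\Lambda^!:=\mathbf R\operatorname{Hom}_\Lambda(D\Lambda,\Lambda)$. Recall that $\Lambda$ is *$n$-representation infinite* if $\operatorname{gl.dim}\Lambda\le n$ and $(\Lambda^!)^{\langle m\rangle}$ is concentrated in degree $-nm$ for all $m$ [HIO].

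**Corollary** *Any $n$-representation infinite algebra $\Lambda$ satisfies*
$$\operatorname{Ddim}\Lambda=\operatorname{exp.dim}\Lambda=r_\Lambda(\Lambda)=n\qquad\text{and}\qquad\operatorname{rep.dim}\Lambda\ge n+1.$$

Proof. The complex $(D\Lambda)^{\langle m+1\rangle}$ is dual to $(\Lambda^!)^{\langle m\rangle}$, so both Serre dimensions are $n$. Moreover $\operatorname{Hom}_\Lambda(D\Lambda,\Lambda)=H_0(\Lambda^!)=0$. The lower bounds follow from 1.1(3) and 1.3. Both $\operatorname{Ddim}\Lambda$ and $r_\Lambda(\Lambda)$ are at most $\operatorname{gl.dim}\Lambda$. ∎

**1.3.2 Example** (1) Let $\Lambda$ be a selfinjective Koszul algebra whose indecomposable projective modules have Loewy length $\ell\ge2$. Then $s(\Lambda)=\ell-1$ and $\rho(\Lambda)=1$. By 1.2 and Auslander's upper bound [A],
$$\ell-1\le\operatorname{exp.dim}\Lambda\le\operatorname{rep.dim}\Lambda\le\ell.$$
Nothing is assumed about the Koszul dual, which may have exponential growth.

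(2) Let $\Lambda$ be a connected $n$-representation finite algebra with $a$ simple modules, whose basic $n$-cluster tilting module $M$ has $b$ indecomposable summands. It is twisted fractionally Calabi–Yau of dimension $n(b-a)/b$ [HI;1.1], so this number is its lower Serre dimension. If $b>na$, then $\operatorname{exp.dim}\Lambda=n$ by 1.3(1).

Suppose that $b>3na$ and $\operatorname{Hom}_\Lambda(D\Lambda,\Lambda)=0$. Then $\operatorname{rep.dim}\Lambda>n$ by 1.3(2), whereas $\operatorname{gl.dim}\operatorname{End}_\Lambda(M)\le n+1$ [I3]. Thus $\operatorname{rep.dim}\Lambda=n+1$, and $M$ attains this value.

**1.3.3 Question** Can the lower bounds $n+1$ in 1.3.1 and $\ell-1$ in 1.3.2(1) for $\operatorname{rep.dim}\Lambda$ be raised by one? Rouquier's theorem gives the value $\ell$ for exterior algebras. Does 1.1 hold in positive characteristic? The torsion-freeness in 2.4 is essential for our proof.

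## 2 Power operation on Hochschild homology

In this section $p$ is an odd prime, the ground field is $\mathbb F:=\mathbb F_p$, and $G=\langle\sigma\rangle$ is cyclic of order $p$. It acts on $p$-th tensor powers by permuting the factors, with the Koszul sign rule.

**2.1** Let $W$ be the complex with $W_i=\mathbb FG$ for all $i\in\mathbb Z$. Its differential is $\sigma-1$ on odd degrees and $1+\sigma+\cdots+\sigma^{p-1}$ on even degrees. For a complex $X$ of $\mathbb FG$-modules, put
$$\widehat H(X):=H_0(W\otimes_{\mathbb FG}X),$$
where the total complex is formed with direct sums. An invariant $0$-cycle $x$ defines the class $[x]$ of $1\otimes x\in W_0\otimes X_0$.

**Lemma** *(1) $W\otimes_{\mathbb FG}X$ is acyclic if $X$ is bounded and acyclic, or if $X$ is bounded below and has free terms.*

*(2) If $z,z'$ are homologous $0$-cycles in a complex $X$ of vector spaces, then $[z^{\otimes p}]=[z'^{\otimes p}]$ in $\widehat H(X^{\otimes p})$.*

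*(3) Let $f:X\to\mathbb F$ be an equivariant chain map. If $[1]$ lies in the image of $\widehat H(f)$, then $f$ is non-zero in the derived category $\mathsf D(\mathbb FG)$.*

Proof. (1) The first case holds since $W$ has free terms. In the second case, $X$ is the union of its bounded subcomplexes $X_{\le i}$, and each $W\otimes_{\mathbb FG}X_i$ is acyclic.

(2) It suffices to treat the chain complex $I$ of an interval, with $z,z'$ its end points. By (1), the augmentation $I^{\otimes p}\to\mathbb F$ induces an isomorphism on $\widehat H$. It sends both classes to $[1]$.

(3) The quotient $W_{\ge0}$ of $W$ is a free resolution of $\mathbb F$. Hence $H_0(\mathbb F\otimes^{\mathbf L}_{\mathbb FG}f)\neq0$. ∎

**2.2 Definition** Let $\mathcal D$ be a small dg category and $N$ a $\mathcal D$-bimodule. For a $\mathcal D^{\otimes p}$-bimodule $L$, let $L_\sigma$ be $L$ with the right action twisted by $\sigma$. Define complexes of $\mathbb FG$-modules by
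$$U(\mathcal D,N):=N^{\otimes p}\otimes\operatorname{Bar}(\mathcal D^{\otimes p}),\qquad V(\mathcal D,N):=N^{\otimes p}\otimes\operatorname{Bar}(\mathcal D^{\otimes p})_\sigma,$$
$$K(\mathcal D):=\operatorname{Hom}\big((\operatorname{Bar}\mathcal D)^{\otimes p},(\Delta^{\otimes p})_\sigma\big).$$
The displayed tensor products and $\operatorname{Hom}$ are taken over $(\mathcal D^{\otimes p})^e$.

The complexes $U$ and $V$ are covariant in $(\mathcal D,N)$. The complex $K(\mathcal D)$ restricts to full subcategories, and restriction along a Morita equivalence is a quasi-isomorphism. For a dg algebra $B$, evaluation at $(1\otimes1)^{\otimes p}$ is an equivariant chain map $\operatorname{ev}:K(B)\to B^{\otimes p}$.

**2.2.1 Lemma** *If $B$ is proper, then $H_{-j}K(B)\cong D\,HH_j(B,(DB)^{\langle p\rangle})$.*

Proof. Since $B\simeq DDB$, the complex $K(B)$ is dual to the derived tensor product of $B^{\otimes p}$ with $(DB)^{\otimes p}$ over $(B^{\otimes p})^e$, twisted by a $p$-cycle. In this product the $2p$ factors $B,DB,\dots,B,DB$ are tensored over $B$ around a single circle. The result is $C(B,(DB)^{\langle p\rangle})$. ∎

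**2.3** For a small category $\mathcal P$, let $\mathbb F[\mathcal P]$ be its linearization, which has the morphisms of $\mathcal P$ as bases.

**Proposition** *Put $\mathcal S:=\mathbb F[\mathcal P]$. For any bounded below complex $N$ of $\mathcal S$-bimodules there is a map*
$$\varphi:HH_0(\mathcal S,N)\to\widehat H(V(\mathcal S,N)),$$
*natural in $N$, such that $\varphi(x)=[x^{\otimes p}]$ for any $0$-cycle $x\in N(X,X)$.*

Proof. In both $U(\mathcal S,N)$ and $V(\mathcal S,N)$, the part of arity $m$ is a direct sum of values of $N^{\otimes p}$. The summands are indexed by $p$-tuples of strings of $m$ composable morphisms in $\mathcal P$, and $G$ permutes them as it permutes the tuples.

The constant tuples span a subcomplex of each. The diagonal functor $\mathcal S\to\mathcal S^{\otimes p}$, given by $a\mapsto a^{\otimes p}$ for $a$ in $\mathcal P$, is fixed by $\sigma$. So these two subcomplexes are the same complex $Y$ of $\mathbb FG$-modules, namely $C(\mathcal S,N^{\otimes p})$ for the diagonal action.

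Since $p$ is prime, $G$ acts freely on the non-constant tuples. Thus $U/Y$ and $V/Y$ are bounded below and have free terms. By 2.1(1) we obtain natural isomorphisms
$$\widehat H(U(\mathcal S,N))\xleftarrow{\ \sim\ }\widehat H(Y)\xrightarrow{\ \sim\ }\widehat H(V(\mathcal S,N)).$$

The shuffle map $C(\mathcal S,N)^{\otimes p}\to U(\mathcal S,N)$ is natural and equivariant. For a $0$-cycle $z$, apply it to $[z^{\otimes p}]$ and define $\varphi(z)$ by the isomorphisms above. By 2.1(2) this depends only on the class of $z$. If $z=x\in N(X,X)$, then its image $x^{\otimes p}$ under the shuffle map already lies in $Y$. ∎

**2.4 Lemma** *Let $\mathcal P$ be an additive $\mathbb Z_p$-linear category with torsion-free morphism groups. Put $\overline{\mathcal P}:=\mathcal P/p\mathcal P$ and $\mathcal S:=\mathbb F[\mathcal P]$. If $N$ is a complex of $\overline{\mathcal P}$-bimodules with $N_t=0$ for $t<2-p$, then $HH_0(\mathcal S,N)\to HH_0(\overline{\mathcal P},N)$ is bijective.*

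Proof. (i) We show that $\operatorname{Tor}_i^{\mathcal S}(\overline{\mathcal P}(-,X),F)=0$ for $0<i<p-1$, any $X\in\mathcal P$ and any covariant $\overline{\mathcal P}$-module $F$.

Let $Q$ be the bar complex computing the homology of the abelian groups $\mathcal P(-,X)$ with coefficients in $\mathbb F$. Its terms $Q_m=\mathcal S(-,X^m)$ are projective $\mathcal S$-modules. Since these groups are torsion-free, $H_mQ=\bigwedge^m\overline{\mathcal P}(-,X)$.

The group $\mu_{p-1}\subset\mathbb Z_p^\times$ acts on $X$ by scalars, hence on $Q$. It acts on $H_mQ$ by $\chi^m$, where $\chi:\mu_{p-1}\xrightarrow{\sim}\mathbb F^\times$ is reduction modulo $p$. The eigenspace $Q^\chi$ is a direct summand of $Q$ with $Q^\chi_0=0$. Its homology occurs only in degrees $m\equiv1\pmod{p-1}$. Thus
$$Q_p^\chi\to\cdots\to Q_2^\chi\to Q_1^\chi\to\overline{\mathcal P}(-,X)\to0$$
is the beginning of a projective resolution.

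As $F$ is additive, $Q_m\otimes_{\mathcal S}F=F(X)^m$. So $Q\otimes_{\mathcal S}F$ is the complex associated with the nerve of $F(X)$, regarded as a simplicial abelian group. It has homology only in degree $1$. The same holds for its summand $Q^\chi\otimes_{\mathcal S}F$, which proves (i).

(ii) The functor $\mathcal S\to\overline{\mathcal P}$ is surjective on morphisms. By (i), the cone of $\overline{\mathcal P}\otimes^{\mathbf L}_{\mathcal S}\overline{\mathcal P}\to\overline{\mathcal P}$ has homology only in degrees $\ge p$. We have
$$C(\mathcal S,N)\simeq(\overline{\mathcal P}\otimes^{\mathbf L}_{\mathcal S}\overline{\mathcal P})\otimes^{\mathbf L}_{\overline{\mathcal P}^e}N.$$
Hence the cone of $C(\mathcal S,N)\to C(\overline{\mathcal P},N)$ has homology only in degrees $\ge2$. ∎

## 3 Hochschild cycles with closed entries

Let $A$ and $\mathcal C$ be as in 0.2. Let $\mathcal P:=Z_0\mathcal C$ be the additive category with the same objects and the closed morphisms of degree $0$. To apply §2, we shall represent Hochschild classes of $\mathcal C$ by cycles over $\mathcal P$ of bounded arity.

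**3.1 Lemma** *For $N=X\boxtimes Y$ and $j>c$, the map $HH_j(\mathcal P,\tau_{\ge c}N)\to HH_j(\mathcal C,N)$ is bijective.*

Proof. Put $F:=\mathcal C(-,X)$, $F':=\mathcal C(Y,-)$ and $H:=\mathcal C(Y,X)$. Composition gives $C(\mathcal C,N)\simeq H$.

(i) We show that composition induces $\tau_{\ge a}F\otimes^{\mathbf L}_{\mathcal P}\tau_{\ge b}F'\simeq\tau_{\ge a+b}H$.

The term of degree $a$ in $\tau_{\ge a}F$ is $\mathcal P(-,X[-a])$. A morphism $f$ of degree $i$ to $X$ is the same as a closed morphism $(f,df)$ of degree $0$ to a shift $I_i$ of the cone of $1_X$. So the term of degree $i>a$ is $\mathcal P(-,I_i)$, and $\tau_{\ge a}F$ is a bounded below complex of representable modules.

Since $I_i$ is contractible, $\tau_{\ge b}F'(I_i)$ is acyclic. Hence only the term of degree $a$ contributes to the tensor product, and it gives $\tau_{\ge a+b}H$.

(ii) Consider the map
$$\bigoplus_{a\in\mathbb Z}\tau_{\ge a+1}F\otimes\tau_{\ge c-a}F'\longrightarrow\bigoplus_{a\in\mathbb Z}\tau_{\ge a}F\otimes\tau_{\ge c-a}F'$$
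which on the $a$-th summand is the difference of the inclusions into the summands $a$ and $a+1$. Summation maps its cone to $\tau_{\ge c}N$. This is a quasi-isomorphism by the Künneth formula. Indeed, for $u+v\ge c$ the space $H_uF\otimes H_vF'$ occurs $u+v-c$ times on the left and $u+v-c+1$ times on the right, and the map between these copies is the boundary map of a path.

By (i), $C(\mathcal P,\tau_{\ge c}N)$ is therefore the cone of the corresponding map $\bigoplus_a\tau_{\ge c+1}H\to\bigoplus_a\tau_{\ge c}H$. This map is injective on homology, and its cokernel in degree $j>c$ is $H_j(H)$. ∎

**3.2 Proposition** *Let $N$ be a cell bimodule of length $d$. Put $N^i:=N$ for $i<0$ and $N^i:=0$ for $i>d$, and define*
$$N'_t:=\{x\in(N^{-t-2})_t\mid dx\in N^{-t-1}\}.$$
*Then $N'$ is a complex of $\mathcal P$-bimodules with $N'_t=0$ for $t<-d-2$, and $HH_0(\mathcal P,N')\to HH_0(\mathcal C,N)$ is surjective.*

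Proof. The first assertions are immediate. The filtration $N'\cap N^i$ has quotients $\tau_{\ge-i-2}(N^i/N^{i+1})$ for $0\le i\le d$. By 3.1, the map $C(\mathcal P,N')\to C(\mathcal C,N)$ induces on each quotient a bijection on homology in degrees $\ge-1$. Hence its cone has no homology in degrees $\ge0$. ∎

## 4 Reduction modulo $p$

**4.1** Let $A$ be a smooth proper dg $k$-algebra. By a theorem of Toën [To], after replacing $A$ by a quasi-isomorphic dg algebra we have $A=A_R\otimes_Rk$. Here $R\subset k$ is a finitely generated subring, and $A_R$ is smooth and proper over $R$ and cofibrant as a complex. For an algebra of finite global dimension, we instead obtain $A_R$ from structure constants and a finite projective bimodule resolution.

"For $R$ large" will mean for all finitely generated subrings of $k$ containing a suitable one. Finitely many finite cell modules, morphisms, chains and relations between them are defined over $R$ for $R$ large. Also, a given perfect complex over $R$ has free homology for $R$ large.

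A *reduction* is a ring homomorphism $R\to\mathbb Z_p$. A bar will denote the resulting base change to $\mathbb F=\mathbb F_p$. Reductions exist for infinitely many $p$: the ring $R$ maps to a number field by the Nullstellensatz, and infinitely many primes split completely in that field.

Given a reduction, let $\mathcal C_p$ be the category of finite cell modules over $A_R\otimes_R\mathbb Z_p$. Its morphism complexes are torsion-free. The category $\overline{\mathcal C}:=\mathcal C_p/p\mathcal C_p$ is Morita equivalent to $\overline A$.

**4.2** The following is the key step.

**Theorem** *Let $d:=\operatorname{Ddim}A$, $E\in\mathcal C$ and $B:=\mathcal C(E,E)$. For $R$ large, take any reduction with $p\ge d+4$ and any chain map $\lambda:\overline B\to\mathbb F$ with $\lambda(1)=1$. Then there is a complex $V$ of $\mathbb FG$-modules with $V_t=0$ for $t<-p(d+2)$, and a morphism $V\to K(\overline{\mathcal C})$, such that the composition*
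$$V\longrightarrow K(\overline{\mathcal C})\longrightarrow K(\overline B)\xrightarrow{\ \lambda^{\otimes p}\circ\,\operatorname{ev}\ }\mathbb F$$
*is non-zero in $\mathsf D(\mathbb FG)$.*

Proof. (i) *Choices over $k$.* Take a cell bimodule $P$ of length $d$ and morphisms $\iota:\Delta\to P$ and $\pi:P\to\Delta$ in the derived category with $\pi\iota=1$. Let $\gamma\in P(E,E)$ be a $0$-cycle representing $\iota(1_E)$.

Put $N:=P^\vee$, $M:=E\boxtimes E$ and $x:=1_E\otimes1_E\in M(E,E)$. The map $M\to P$, $x\mapsto\gamma$, has a dual $g:N\to M$. For any bimodule $L$, the map $g\otimes1:N\otimes_{\mathcal C^e}L\to M\otimes_{\mathcal C^e}L$ is the evaluation at $\gamma$,
$$\operatorname{Hom}_{\mathcal C^e}(P,L)\to L(E,E).\tag{a}$$
Taking $L=\Delta$, we see that $\pi$ defines a class in $HH_0(\mathcal C,N)$ whose image in $HH_0(\mathcal C,M)=H_0B$ is $1_E$. This image is the class of $x$.

By 3.2, the class of $\pi$ comes from a $0$-cycle $z\in C(\mathcal P,N')$. Put $M':=\tau_{\ge-d-2}M$. Then $g(N')\subseteq M'$, since $N'$ vanishes below degree $-d-2$. By 3.1 there is a chain $h\in C(\mathcal P,M')$ with
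$$g(z)-x=dh.\tag{b}$$

(ii) *Descent.* Define $\mathcal C$, $\mathcal P$, $N'$ and $M'$ over subrings of $k$ by the same formulas. These constructions and their Hochschild complexes commute with filtered unions of subrings. So for $R$ large, $E,P,\gamma,z,h$ are defined over $R$, the chain $z$ is a cycle, and (b) holds. Since $A_R$ is a perfect bimodule, $\iota$ is also defined over $R$ for $R$ large, with $\iota(1_E)=[\gamma]$.

Now take a reduction. Put $\mathcal P_p:=Z_0\mathcal C_p$, $\overline{\mathcal P}:=\mathcal P_p/p\mathcal P_p$ and $\mathcal S:=\mathbb F[\mathcal P_p]$. Let $\overline N{}'$ and $\overline M{}'$ be obtained by forming $N'$ and $M'$ over $\mathbb Z_p$ and then reducing modulo $p$. They map to $\overline N$ and $\overline M$, compatibly with $g$ and with the functors $\mathcal S\to\overline{\mathcal P}\to\overline{\mathcal C}$.

(iii) *The power of the cycle.* Since $p\ge d+4$, Lemma 2.4 applies to $\overline N{}'$ and $\overline M{}'$. By (b), there is a class $\zeta\in HH_0(\mathcal S,\overline N{}')$ such that $g(\zeta)$ is the class of $x$ in $HH_0(\mathcal S,\overline M{}')$.

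Put $V:=V(\mathcal S,\overline N{}')$, which vanishes below degree $-p(d+2)$. By 2.3, the class $\varphi(\zeta)\in\widehat H(V)$ is sent by $g$ to $[x^{\otimes p}]$. Consider the equivariant composition
$$V\to V(\overline{\mathcal C},\overline N)\xrightarrow{g}V(\overline{\mathcal C},\overline M)\to\overline M^{\otimes p}\otimes_{(\overline{\mathcal C}^{\otimes p})^e}(\Delta^{\otimes p})_\sigma=\overline B^{\otimes p}\xrightarrow{\lambda^{\otimes p}}\mathbb F,\tag{c}$$
whose third arrow is the augmentation of the bar resolution. That arrow sends $x^{\otimes p}$ to $1^{\otimes p}$, so (c) sends $\varphi(\zeta)$ to $[1]$. By 2.1(3), (c) is non-zero in $\mathsf D(\mathbb FG)$.

(iv) *Factorization.* Represent $\overline\iota$ by a chain map $\operatorname{Bar}\overline{\mathcal C}\to\overline P$. The bimodule $\overline M$ is a sub-bimodule of $\operatorname{Bar}\overline{\mathcal C}$ with semi-free quotient. So, after a homotopy, we may assume that this chain map sends $x$ to $\gamma$. We obtain equivariant maps
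$$V(\overline{\mathcal C},\overline N)\to\overline N^{\otimes p}\otimes(\Delta^{\otimes p})_\sigma=\operatorname{Hom}(\overline P^{\otimes p},(\Delta^{\otimes p})_\sigma)\xrightarrow{(\overline\iota^{\otimes p})^*}K(\overline{\mathcal C})\to K(\overline B)\xrightarrow{\operatorname{ev}}\overline B^{\otimes p}.$$
The last three arrows compose to the evaluation at $\gamma^{\otimes p}$. By (a), the whole composition is the map $V(\overline{\mathcal C},\overline N)\to\overline B^{\otimes p}$ in (c). ∎

**4.3** We need estimates which do not depend on the reduction.

**Lemma** *Assume that $E\in\mathcal C$ is not contractible and that $B=\mathcal C(E,E)$ is smooth. For any $\varepsilon>0$ there is a constant $c_0$ such that, for $R$ large and any reduction, $K(\overline B)$ has homology only in degrees $t$ with*
$$-(\overline{\operatorname{Sdim}}B+\varepsilon)p-c_0\ \le\ t\ \le\ -(\underline{\operatorname{Sdim}}B-\varepsilon)p+c_0.$$

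Proof. For any perfect dg module $X$, the module $X\oplus X[1]$ is quasi-isomorphic to a finite semi-free module [Th]. So there is a quasi-isomorphism $Q\to B\oplus B[1]$ from a finite semi-free bimodule $Q$, say with generators in degrees $[-c,c]$. For $R$ large it is defined over $R$. Its cone is perfect over $R$, so it is a quasi-isomorphism over $R$ for $R$ large.

Consequently, let $X$ and $Y$ be $\overline B$-bimodules with homology in degrees $[a,b]$ and $[a',b']$. Then $X\otimes^{\mathbf L}_{\overline B}Y$ has homology in $[a+a'-c,\,b+b'+c]$, and $C(\overline B,X)$ has homology in $[a-c,\,b+c]$.

Put $a_m:=\inf(DB)^{\langle m\rangle}$ and $b_m:=\sup(DB)^{\langle m\rangle}$. Choose $m_0$ such that
$$(a_{m_0}-c)/m_0>\underline{\operatorname{Sdim}}B-\varepsilon,\qquad (b_{m_0}+c)/m_0<\overline{\operatorname{Sdim}}B+\varepsilon.$$
The powers of $DB$ can be formed over $R$. They are perfect over $R$ and commute with base change. Hence for $R$ large and all $m\le m_0$, the complex $(D\overline B)^{\langle m\rangle}$ has homology in $[a_m,b_m]$.

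Write $p=qm_0+r$ with $1\le r\le m_0$. Then $C(\overline B,(D\overline B)^{\langle p\rangle})$ has homology in
$$[\,q(a_{m_0}-c)+a_r-c,\ \ q(b_{m_0}+c)+b_r+c\,].$$
The assertion follows from 2.2.1. ∎

**4.4 Proof of 1.1** (1) Replacing $E$ by $E\oplus E[1]$ does not change the Morita equivalence class of $B$. So we may assume $E\in\mathcal C$ by [Th]. Fix $\varepsilon>0$, and take $R$ large enough for 4.2 and for 4.3 applied to both $A$ and $B$. We may also assume that $B$ has free homology over $R$. Then $\overline B$ is not acyclic, so a map $\lambda$ as in 4.2 exists.

By 4.2, the morphism $K(\overline A)\simeq K(\overline{\mathcal C})\to K(\overline B)$ is non-zero in $\mathsf D(\mathbb FG)$. By $(*)$ and 4.3,
$$-(\overline{\operatorname{Sdim}}A+\varepsilon)p-c_0\le-(\underline{\operatorname{Sdim}}B-\varepsilon)p+c_0$$
for infinitely many $p$, with $c_0$ independent of $p$. Dividing by $p$ and letting $p\to\infty$ gives $\underline{\operatorname{Sdim}}B\le\overline{\operatorname{Sdim}}A+2\varepsilon$. Since $\varepsilon$ is arbitrary, (1) follows.

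(2) Take $E=A$. By 4.2, the morphism $K(\overline A)\to\mathbb F$ is non-zero. Thus $-(\overline{\operatorname{Sdim}}A+\varepsilon)p-c_0\le0$ for infinitely many $p$, and (2) follows.

(3) Again take $E=A$. By 4.2, the morphism $V\to K(\overline A)$ is non-zero. Thus $-p(d+2)\le-(\underline{\operatorname{Sdim}}A-\varepsilon)p+c_0$ for infinitely many $p$. This gives $\underline{\operatorname{Sdim}}A\le\operatorname{Ddim}A+2$. Applying this inequality to $A^{\otimes m}$, we obtain
$$m\,\underline{\operatorname{Sdim}}A\le m\operatorname{Ddim}A+2$$
for every $m$, which proves (3). ∎

**4.5 Proof of 1.2** Put $s:=s(\Lambda)$ and $\rho:=\rho(\Lambda)$. We apply 4.2 to $A=\Gamma$, $E=e\Gamma$ and $B=\Lambda$, using a basis of $\Gamma$ which contains a homogeneous basis of $\Lambda$.

For $R$ large, every $\overline\Lambda$ is graded with $\overline\Lambda_0$ separable. Moreover $D\overline\Lambda$ is projective on each side and is generated, as a left module, in internal degrees $\le-s$. Since $D\overline\Lambda$ lies in internal degrees $\le0$, the power $(D\overline\Lambda)^{\langle p\rangle}$ is an ordinary bimodule lying in internal degrees $\le-(p-1)s$.

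Fix $\varepsilon>0$, and choose $j_0$ with $T_{j_0}\le(\rho+\varepsilon)j_0$. For $R$ large, the first $j_0$ steps of the minimal graded resolution of $\Lambda_0$ are defined over $R$, with $R$-free syzygies. Hence the top degrees $\overline T_j$ of the syzygies of $\overline\Lambda_0$ satisfy $\overline T_j\le T_j$ for $j\le j_0$. By subadditivity,
$$\overline T_j\le(\rho+\varepsilon)j+c_1\qquad\text{for all }j,$$
where $c_1$ does not depend on the reduction.

The $j$-th term of the minimal graded bimodule resolution of $\overline\Lambda$ is generated by $\operatorname{Tor}_j^{\overline\Lambda}(\overline\Lambda_0,\overline\Lambda_0)$, which lies in internal degrees $\le\overline T_j$. Therefore $HH_j(\overline\Lambda,(D\overline\Lambda)^{\langle p\rangle})$ vanishes in internal degree $0$ unless
$$(\rho+\varepsilon)j+c_1\ge(p-1)s.$$

The internal grading decomposes $K(\overline\Lambda)$ as a complex of $\mathbb FG$-modules. Let $K^0$ be the summand of internal degree $0$. The isomorphism 2.2.1 respects the grading, so
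$$\sup K^0\le-\frac{(p-1)s-c_1}{\rho+\varepsilon}.$$

Choose $\lambda$ vanishing on $\overline\Lambda_{>0}$. Then $\lambda^{\otimes p}\circ\operatorname{ev}$ factors through the projection onto $K^0$. By 4.2, the morphism $K(\overline\Gamma)\simeq K(\overline{\mathcal C})\to K^0$ is non-zero. By $(*)$ and 4.3 applied to $\Gamma$,
$$\frac{(p-1)s-c_1}{\rho+\varepsilon}\le(\overline{\operatorname{Sdim}}\,\Gamma+\varepsilon)p+c_0$$
for infinitely many $p$. Letting $p\to\infty$ and then $\varepsilon\to0$ gives $s/\rho\le\overline{\operatorname{Sdim}}\,\Gamma$. The last assertion of 1.2 follows from $\overline{\operatorname{Sdim}}\,\Gamma\le\operatorname{gl.dim}\Gamma$. ∎
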